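\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\InfPi}[1]{\Pi_{\infty}^{(#1)}}
\newcommand{\CS}{\mathcal S}
\newcommand{\CR}{\mathcal R}
\newcommand{\me}{\mathrm e}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{There is only one gap between\\ $r$-graph Tur\'an densities when $r\ge9$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H os proved that $(0,r!/r^r)$ contains no Tur\'an density of $r$-graphs, and Pikhurko proved that every other gap is shorter. We show that for $r\ge9$ there is no other gap: the Tur\'an densities form the set $\{0\}\cup[r!/r^r,1]$. This was known for $r\ge18$. We also show that, for every $r\ge4$, the Tur\'an densities contain an interval that starts at $r!/r^r$. In particular, $3/32$ is not a jump for $4$-graphs.
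\end{abstract}

\section{Introduction}

For a possibly infinite family $\mathcal F$ of $r$-graphs, let $\mathrm{ex}(n,\mathcal F)$ be the largest size of an $n$-vertex $r$-graph with no subgraph in $\mathcal F$. The \emph{Tur\'an density} of $\mathcal F$ is $\lim_{n\to\infty}\mathrm{ex}(n,\mathcal F)/\binom nr$. The set $\InfPi r$ of all these numbers is closed, and the densities of finite families are dense in it \cite{BS,P14}. A \emph{gap} is an open subinterval of $(0,1)$ that misses $\InfPi r$, and a \emph{jump} is the left endpoint of a gap. Put $\alpha_r:=r!/r^r$.

Erd\H os \cite{E} proved that $(0,\alpha_r)$ is a gap. He conjectured that every number in $[0,1)$ is a jump, which Frankl and R\"odl \cite{FR} disproved, and he asked separately whether $\alpha_r$ is a jump. Baber and Talbot \cite{BT} found further gaps for $r=3$. Pikhurko \cite{P15} proved that, for $r\ge3$, every gap other than $(0,\alpha_r)$ has length less than $\alpha_r$. He noted that for no $r\ge4$ was it known whether a second gap exists.

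There has been much progress in 2026. Liu and Mubayi \cite{LM} showed that $4/9$ is not a jump for $r=3$. Liu and Pikhurko \cite{LP} showed that $\InfPi r$ contains an interval ending at $1$ for every $r\ge3$. Gu \cite{Gu} showed that $\alpha_r$ is not a jump for $r\ge5$; see also Gillott and Shaw \cite{GS}. Li, Liu and Mubayi proved that $[\alpha_r,1]\subseteq\InfPi r$ for all large $r$, and an AI-generated proof gives this for $r\ge18$. We know the last two results from the account in \cite[Section~1]{LL}. Here we lower the threshold to~$9$.

\begin{theorem}\label{th:all}
For every $r\ge9$, we have $\InfPi r=\{0\}\cup[\alpha_r,1]$.
\end{theorem}

For smaller $r$ we determine the beginning of the set.

\begin{theorem}\label{th:four}
There is $\delta>0$ such that $[\alpha_r,(1+\delta)\alpha_r]\subseteq\InfPi r$ for every $r\ge4$.
\end{theorem}

\begin{corollary}
For every $r\ge4$, the number $r!/r^r$ is not a jump.\qed
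\end{corollary}

To our knowledge the case $r=4$ of the corollary is new. It leaves only $r=3$ of the question of Erd\H os. One would like to have Theorem~\ref{th:all} for all $r\ge4$ (it is false for $r=3$ by \cite{BT}). We do not prove this: for $4\le r\le8$ we cannot exclude gaps above $(1+\delta)\alpha_r$.

Some ingredients come from earlier work. Adding edges one at a time is the method of \cite{P15}. Cones and products of hypergraphs are used in \cite{Pe,Gr,GS}, and recursion inside parts in \cite{P14}. Controlling the optimal weights by auxiliary edges and then overlapping intervals is the strategy of Li, Liu and Mubayi, as described in \cite{LL}. Our main step is different. A gap would force the Lagrangian to cross it when one box of edges is added. We subdivide this box repeatedly, without changing the Lagrangian, until it is too light to do so.

Section~\ref{prelim} sets up this procedure. Theorems~\ref{th:all} and~\ref{th:four} are proved in Sections~\ref{first} and~\ref{second}, which are independent of each other.

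\section{Preliminaries}\label{prelim}

A \emph{weighting} of an $r$-graph $G$ is a map $x:V(G)\to[0,\infty)$ of total mass $r$. Its \emph{value} is $\sum_{e\in G}\prod_{v\in e}x_v$, and $\lambda(G)$ is the largest value. Thus a single edge has $\lambda=1$. We write $x(U)$ for the mass of a set $U$. Replacing a vertex by \emph{clones} that share its weight does not change the value.

Let $\CS_r$ be the closure of the set of all $\lambda(G)$. By \cite{BS,P14},
\[
\InfPi r=\alpha_r\CS_r .
\]
For $D=(d_1,\dots,d_k)$ with sum $r$, let $\CS_D\subseteq\CS_r$ be the closure of the set of $\lambda(G)$, where $V(G)$ has $k$ parts and every edge has $d_i$ vertices in the $i$-th part. We call $D$ the \emph{profile} of such an edge. Put $M_D(x_1,\dots,x_k):=\prod_{i:d_i>0}(x_i/d_i)^{d_i}$. This is at most $1$ when $\sum x_i=r$.

\begin{lemma}\label{lm:sum}
If $D_1,\dots,D_m$ are distinct profiles on $k$ parts and $q_j\in\CS_{D_j}$, then the maximum of $\sum_jq_jM_{D_j}(x)$ over $x\ge0$ with $\sum x_i=r$ lies in $\CS_r$. It is a limit of numbers $\lambda(G)$ where $G$ has edges of these profiles only.
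\end{lemma}

\begin{proof}
By continuity, assume that $q_j=\lambda(G_j)$, where all parts of $G_j$ are non-empty. Let the $i$-th part of $G$ be the Cartesian product of the $i$-th parts of the $G_j$. A set of profile $D_j$ is an edge if its $j$-th coordinates form an edge of $G_j$. If the parts have masses $x_i$, then by homogeneity these edges weigh at most $q_jM_{D_j}(x)$. A product weighting attains all these bounds at once.
\end{proof}

Likewise, the unions of an edge of $G$ and an edge of a vertex-disjoint $H$ form a hypergraph with Lagrangian $\lambda(G)\lambda(H)$. Hence $\CS_k\CS_l\subseteq\CS_{(k,l)}$ and $\CS_r\subseteq\CS_{r+1}$.

If $s=dk$ and $0\le q\le(1-d^{1-s})^{-1}$, then
\begin{equation}\label{eq:amgm}
\max_{x_1+\dots+x_d=s}\Big(\prod_{i}(x_i/k)^k+q\sum_{i}(x_i/s)^s\Big)=1+qd^{1-s}.
\end{equation}
This follows from $(\sum x_i)^s\ge\sum x_i^s+(d^s-d)\prod x_i^k$, a case of the AM--GM inequality.

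\medskip\noindent\textbf{Cuts.}
A \emph{cut} of a set $U$ is a partition into two sides. Its \emph{bias} $\beta$ is the difference of their masses, and it is \emph{balanced} if $\beta=0$. The pairs that it separates weigh $(x(U)^2-\beta^2)/4$. In our hypergraphs certain tuples of vertices, called \emph{indices}, each have their own cut, and an index together with a separated pair is an edge. A \emph{cell} is a set of indices.

To \emph{split} $T\subseteq U$ into $k$ parts using $k$ disjoint cells is to impose the following rule. The set $T$ is partitioned into $T_1,\dots,T_k$, there is a set $Z\subseteq U\setminus T$, and every index in the $j$-th cell has the cut with one side $Z\cup T_j$. The biases $\beta_j$ then satisfy
\begin{equation}\label{eq:split}
4\sum_j\big(x(T_j)-x(T)/k\big)^2\le\sum_j\beta_j^2 .
\end{equation}
If $U=T=T_1\cup\dots\cup T_4$, the same inequality holds for the three cuts with two of these classes on each side. We call them the \emph{Hadamard cuts}.

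\medskip\noindent\textbf{Critical boxes.}
A \emph{scheme} $(\CR,E)$ describes a class of hypergraphs, its \emph{models}, whose vertices lie in named classes. The rules $\CR$ prescribe the cuts of some indices, and the other cuts are \emph{free}. The parameter $E$ is a union of \emph{boxes} (products of classes) and specifies the edges of one special kind. Let $\Lambda(\CR,E)$ be the supremum of $\lambda$ over all models.

Suppose that these suprema avoid an interval $(\sigma,\tau)$, and put $\eta:=(\tau-\sigma)/2$. A box $K$ is \emph{critical} for $(\CR,E)$ if $\Lambda(\CR,E)\le\sigma$ and $\Lambda(\CR,E\cup K)\ge\tau$.

In a \emph{round} we split some classes, including factors of $K$, using cells whose cuts are still free and govern no special edge. In our applications, every weighted model of value above $\sigma$ can be modified, after cloning, so that these classes are split equally and the new cuts are balanced. This does not lower the value. Thus the new rules $\CR'$ satisfy $\Lambda(\CR',E\cup K)\ge\tau$, and clearly $\Lambda(\CR',E)\le\sigma$. Adding the sub-boxes of $K$ to $E$ one at a time, we find a new critical box. In this way we obtain critical boxes $K_0\supseteq K_1\supseteq\cdots$ for schemes $(\CR_k,E_k)$, where the sets $E_k$ increase and the sets $E_k\cup K_k$ decrease.

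\begin{lemma}\label{lm:loss}
Take a weighted model of $(\CR_n,E_n\cup K_n)$ of value above $\sigma+\eta$. Let $w_k$ be the weight of all the special edges that $K_k$ would give. Let $\ell_j\ge0$ be the gain in value from replacing the cuts prescribed in round $j$ by balanced ones. Then
\[
\ell_{k+1}+\dots+\ell_n\le w_k-\eta\qquad\text{for }0\le k\le n.
\]
\end{lemma}

\begin{proof}
Delete the special edges in $K_k$ and balance the cuts of rounds $k+1,\dots,n$. The result is a model of $(\CR_k,E_k)$, so its value is at most $\sigma$.
\end{proof}

\section{Proof of Theorem~\ref{th:all}}\label{first}

\begin{lemma}\label{lm:seed}
$[1,10/9]\subseteq\CS_{(6,3)}$.
\end{lemma}

\begin{proof}
For $0\le j\le3$, let $\lambda_j$ be the maximum of $y_1y_2y_3+\sum_{i\le j}y_i^3/27$ subject to $y_1+y_2+y_3=3$. Then $\lambda_j\in\CS_{(6,3)}$, $\lambda_0=1$ and, by \eqref{eq:amgm}, $\lambda_3=10/9$. If the lemma fails, then $\CS_{(6,3)}$ misses an interval $(\sigma,\tau)$ with $\lambda_{j-1}\le\sigma<\tau\le\lambda_j$ for some $j$.

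\medskip\noindent\emph{The scheme.}
Throughout, $\{f,g,h\}=\{1,2,3\}$. A model has three triples $Y_1,Y_2,Y_3$ of vertices and a set $X$ divided into twelve classes $X_{f,i}$ with $f\le3$ and $i\le4$. Put
\[
B_f:=X_{f,1}\cup\dots\cup X_{f,4},\qquad P_{f,i}:=X_{g,i}\cup X_{h,i}.
\]
Every transversal of $P_{f,1},\dots,P_{f,4}$ is an index with a cut of $B_f$. This defines a $6$-graph $H_f$ on $X$. The edges of the model are the unions of
\begin{itemize}
\item[(a)] an edge of $H_f$ and a transversal of $Y_1,Y_2,Y_3$ that uses the $f$-th vertex of $Y_j$;
\item[(b)] $Y_i$, for $i<j$, and an edge of some complete $6$-partite $6$-graph on $X$;
\item[(c)] $Y_j$ and a member of $E$ (the special edges).
\end{itemize}
By homogeneity we consider only weightings with $x(X)=6$. Write $x_{f,i}:=x(X_{f,i})$.

There are $64$ initial boxes: for each $f$ choose one of $X_{f,1},X_{f,2}$ and one of $X_{f,3},X_{f,4}$. Let $\pi_f:=1$ if the chosen pair is $(1,3)$ or $(2,4)$, and $\pi_f:=-1$ otherwise. The vector $\pi$ divides the boxes into eight \emph{groups}. The parity of the number of chosen classes $X_{f,1}$ divides each group into two \emph{halves}. List the boxes group by group and half by half, starting with the four groups with $\pi_1\pi_2\pi_3=1$.

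With no box in $E$ we have $\Lambda=\lambda_{j-1}$, and with all of them $\Lambda=\lambda_j$. Adding the boxes in order, we find a critical box $K_0=\prod_f(T_f^0\times Z_f)$, where $T_f^0\in\{X_{f,1},X_{f,2}\}$ and $Z_f\in\{X_{f,3},X_{f,4}\}$.

\medskip\noindent\emph{The rounds.}
The box $K_k$ will be $\prod_f(T_f^k\times Z_f)$. For $k\ge1$ put $U^k_{g,f}:=T_g^{k-1}\setminus T_g^k$. Let $U^0_{g,f}$ be the other class of the part $P_{f,1}$ or $P_{f,2}$ that contains $T_g^0$.

In round $k+1$ we divide each $T_f^k$ into two parts and impose the splitting rule for these parts twice, once for each $g\ne f$. The two cells used for $g$ consist of the indices of $H_f$ that have
\begin{itemize}
\item a vertex in $U^k_{g,f}$ and any vertex in the other one of $P_{f,1},P_{f,2}$,
\item a vertex in $X_{g,3}$, and
\item a vertex in $X_{g,4}$ (first cell) or in $X_{h,4}$ (second cell).
\end{itemize}
For each $f$, all these cells are disjoint. The new cuts can always be balanced, by splitting $T_f^k$ equally and letting $Z$ take half of the remaining mass of $B_f$.

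Put $\theta:=\ln(3/2)$ and perform $n>\ln(1/\eta)/(\eta\theta)$ rounds. Take a weighted model as in Lemma~\ref{lm:loss} in which the weights on $Y_1\cup Y_2\cup Y_3$ are optimal for the given weights on $X$. Let $Q>1$ be its value.

\medskip\noindent\emph{The weights outside $X$.}
Put $y_i:=x(Y_i)$. Then $Q=e_0y_1y_2y_3+\sum_i e_iy_i^3/27$, where the coefficients lie in $[0,1]$ and do not change when the $Y_i$ are rescaled. If $y:=\max y_i$, then making the other two masses equal gives
\[
1<Q\le y_1y_2y_3+\sum_i\frac{y_i^3}{27}\le1+\frac{(y-3)(2y-3)(5y-3)}{36},
\]
so $y<3/2$. With $t_i:=e_iy_i^3/27$, optimality gives $(y_f-1)Q=2t_f-t_g-t_h$. Hence $y-1\le2y^3/27$, so $y<1.1$. Then every $t_i<0.05$ and every $y_i>0.9$. It follows that $y_j^3\le1.35\,y_1y_2y_3$.

Let the vertices of $Y_j$ have weights $u_1y_j,u_2y_j,u_3y_j$. In $Q$, the coefficient of $H_f$ is $c_f:=u_fy_1y_2y_3$ and that of $E$ is $m:=u_1u_2u_3y_j^3$. We have $m>0$ because $Q>\sigma$. Since $u_gu_h\le1/4$ and $u_g\sqrt{u_fu_h}\le1/8$,
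\begin{equation}\label{eq:ratio}
m\le0.3375\,c_f\qquad\text{and}\qquad 8m\le1.35\sqrt{c_fc_h}.
\end{equation}

\medskip\noindent\emph{The twelve classes are nearly equal.}
We claim that
\begin{equation}\label{eq:D}
\sum_{f,i}(x_{f,i}-1/2)^2<0.26^2 .
\end{equation}
Put $z_{f,i}:=x(P_{f,i})$ for $i\le4$ and $z_{f,5}=z_{f,6}:=x(B_f)/2$. The weight of $H_f$ is at most $\prod_iz_{f,i}$, and $\sum_iz_{f,i}=6$. Let $\Sigma:=\sum_{f,i}(z_{f,i}-1)^2$ and
\[
F(s):=1-\exp\Big(-\frac{s}{2+4\sqrt s/3}\Big).
\]
The function $F$ is increasing and concave, with $F(0)=0$. The inequality $t-\ln(1+t)\ge t^2/(2+\frac43\max\{t,0\})$ and the subadditivity of $F$ give $\sum_f(1-\prod_iz_{f,i})\ge F(\Sigma)$.

Let $I$ be the union of the halves listed before the half containing $K_0$, and let $I^+$ be $I$ together with that half. Write $|I|$ for the number of boxes and $\nu(I)$ for their weight. Keep the weights outside $X$, replace $E$ by $I$, give every class mass $1/2$, and balance all cuts and the partitions in (b). The resulting value is at most $\sigma$. Comparing it with $Q$ and using \eqref{eq:ratio}, we get
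\begin{equation}\label{eq:F}
F(\Sigma)\le0.3375\,\varepsilon,\qquad\text{where }\varepsilon:=\nu(I^+)-|I|/64\le1 .
\end{equation}
As $F(1.5)>0.338$, we have $\Sigma<1.5$.

To bound $\varepsilon$, rescale each $B_f$ to mass $2$. This does not decrease $\nu(I^+)$. Let $\tilde x_{f,i}$ be the new masses, $v_f:=\sum_i(\tilde x_{f,i}-1/2)^2$ and $v:=\sum_fv_f$. Put $\mu_f:=z_{f,5}-1$ and $\mu:=-\min_f\mu_f$. Since $\sum\mu_f=0$,
\[
\Sigma\ge\sum_{f,i}(x_{f,i}-1/2)^2+2\sum_f\mu_f^2=\sum_f\big((1+\mu_f)^2v_f+3\mu_f^2\big)\ge(1-\mu)^2v+4.5\mu^2 .
\]
Minimising over $\mu$ shows that $v\le\Sigma/(1-\Sigma/4.5)$.

The two numbers $\tilde x_{f,1}\tilde x_{f,3}+\tilde x_{f,2}\tilde x_{f,4}$ and $\tilde x_{f,1}\tilde x_{f,4}+\tilde x_{f,2}\tilde x_{f,3}$ have sum at most $1$, and each is at most $(1+v_f)/2$. So the group $\pi$ weighs at most $\prod_f(1+\pi_fb_f)/8$ for some $b_f$ with $|b_f|\le\min\{1,v_f\}$.

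Sum this over an initial segment of groups. A complete parity class contributes nothing to the terms of degree one or two. On a parity class we have $\pi_g\pi_h=\pm\pi_f$. Over a proper non-empty subset of the class, the sums of the $\pi_f$ have absolute values $(1,1,1)$ or $(2,0,0)$ in some order. Thus the segment exceeds its proportion of the $64$ boxes by at most
\[
\tfrac14\sum_f|b_f|+\tfrac12|b_1b_2b_3|\le\psi:=v/4+v^3/54 .
\]
This gives $\varepsilon\le1/8+\psi$.

The two halves of a group differ in weight by $|\Delta_1\Delta_2\Delta_3|$, where $\Delta_f=\tilde x_{f,1}\tilde x_{f,3}-\tilde x_{f,2}\tilde x_{f,4}$, possibly with $3$ and $4$ interchanged. If $\tilde x_{f,1}+\tilde x_{f,3}=1+t$ and $v_f\le1$, then $|\Delta_f|\le|t|+(v_f-t^2)/2\le\sqrt{v_f}$. Averaging the bounds for two consecutive initial segments, we obtain
\[
\varepsilon\le1/16+\psi+\tfrac12(v/3)^{3/2}\qquad\text{if }v\le1 .
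\]

After substituting $v=\Sigma/(1-\Sigma/4.5)$, both bounds are convex in $\Sigma$. Their values are as follows.
\[
\begin{array}{c|ccc}
\Sigma&1.5&0.25&0.0676\\\hline
F(\Sigma)>&0.338&0.089&0.0283\\
\text{first bound}<&0.899&0.192&\\
\text{second bound}<&&0.143&0.0815
\end{array}
\]
So \eqref{eq:F} fails at the ends of $[0.25,1.5]$ and of $[0.0676,0.25]$, and by concavity it fails throughout. Hence $\Sigma<0.26^2$, which proves \eqref{eq:D}.

\medskip\noindent\emph{The losses.}
Put $t_f^k:=x(T_f^k)$, $G_k:=t_1^kt_2^kt_3^k$, $\zeta:=\prod_fx(Z_f)$ and $M:=m\zeta$. Then $w_k=MG_k$, so $\eta\le MG_k\le1$ for all $k\le n$. Let $\delta_f:=2t_f^{k+1}-t_f^k$.

By \eqref{eq:split}, the two cells used for $g$ in $H_f$ contribute at least $c_f\,x(U^k_{g,f})\,\xi\,\delta_f^2$ to $\ell_{k+1}$. Here $\xi$ is the product of the masses of three distinct classes: $X_{g,3}$, the lighter class of $P_{f,4}$, and the lighter class of the unrestricted part. We have $\ln(1+2d)\le2d$, and $-\ln(1-2d)\le2.83d$ for $0\le d\le0.26$. So \eqref{eq:D} and the Cauchy--Schwarz inequality give
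\[
\zeta/\xi\le\exp\big(0.26\sqrt{3\cdot2^2+3\cdot2.83^2}\big)<4.8 .
\]
Put $u_g^k:=\min_{f\ne g}x(U^k_{g,f})$. By \eqref{eq:ratio} and $16/(1.35\cdot4.8)>1/\theta$,
\[
\ell_{k+1}\ge\frac{\zeta}{4.8}\sum_gu_g^k(c_f\delta_f^2+c_h\delta_h^2)\ge\frac M\theta\sum_gu_g^k\,|\delta_f\delta_h| .
\]
Also $\delta_f\delta_h\ge2t_f^{k+1}t_h^{k+1}-t_f^kt_h^k$, because $t^{k+1}\le t^k$. Therefore
\begin{equation}\label{eq:step}
\ell_{k+1}\ge\frac M\theta\,s_k\,(2G_{k+1}-G_k),\qquad\text{where }s_k:=\sum_gu_g^k/t_g^k .
\end{equation}

For $k\ge1$ we have $s_k\ge\rho_k:=\ln(G_{k-1}/G_k)$. By \eqref{eq:D}, $s_0\ge3\cdot0.24/0.76>\theta$. As $\sum_k\rho_k\le\ln(1/\eta)$, there is $N$ with $1\le N\le n$ and $\rho_N<\eta\theta$. Let $k_0<N$ be the largest index such that $k_0=0$ or $\rho_{k_0}\ge\theta$, and redefine $\rho_{k_0}:=\theta$.

For $k_0\le k<N$ we now have $s_k\ge\rho_k$, and both $\rho_k$ and $\rho_{k+1}$ are at most $\theta$. In particular $2G_{k+1}>G_k$. Since $2\theta(\me^\rho-1)\le\rho$ for $0\le\rho\le\theta$,
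\[
\rho_k(2G_{k+1}-G_k)\ge\rho_kG_k-\rho_{k+1}G_{k+1}.
\]
Summing \eqref{eq:step} gives
\[
\ell_{k_0+1}+\dots+\ell_N\ge MG_{k_0}-MG_N\rho_N/\theta>w_{k_0}-\eta,
\]
contrary to Lemma~\ref{lm:loss}.
\end{proof}

\begin{lemma}\label{lm:145}
$[1,1.45]\subseteq\CS_9$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:sum} to $(x/6)^6(y_1y_2y_3+q\sum y_i^3/27)$. By \eqref{eq:amgm}, if $q\in\CS_{(6,3)}$ and $q\le9/8$, then $1+q/9\in\CS_{(6,3)}$. Iterating from Lemma~\ref{lm:seed} gives $[1,9/8]\subseteq\CS_9$. Let $a\ge9/8$ be maximal with $[1,a]\subseteq\CS_9$.

For $p\in\CS_9$ and $q\in\CS_7$, Lemma~\ref{lm:sum} shows that $\CS_9$ contains
\[
f(p,q):=\max_{x+y=9}\big(p(x/9)^9+q(x/7)^7(y/2)^2\big)=\max_{u\ge0}\frac{p+q\kappa u^2}{(1+u)^9},
\]
where $\kappa:=9^9/(4\cdot7^7)=117.60\ldots$ Call $q\in\CS_7$ \emph{good} if $f(1,q)\le a$. For good $q$, continuity in $p$ and the maximality of $a$ give $f(a,q)\le a$. Taking $u=1/4$, we get $a\ge1.139q$.

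For $q\ge1$, the maximum defining $f(1,q)$ is attained at $u=\big(1+\sqrt{1-63/(q\kappa)}\big)/7$. Thus $f(1,1)<1.122$, so $1$ is good. Moreover, $\kappa u^2<8$ when $q\le4/3$. Hence $f(1,q')\le f(a,q)$ whenever $1\le q\le q'\le4/3$ and $8(q'-q)\le a-1$. So if $q$ is good, then so is every $q'\in\CS_7$ with
\begin{equation}\label{eq:next}
q\le q'\le\min\{4/3,\ q+(1.139q-1)/8\}.
\end{equation}

By \eqref{eq:amgm}, its iterates and Lemma~\ref{lm:sum}, we have
\[
\tfrac{10}9,\tfrac98\in\CS_3,\qquad \tfrac{65}{64},\tfrac87\in\CS_4,\qquad\tfrac{33}{32}\in\CS_6 .
\]
Also $\CS_3$ contains $\chi:=\max_{x+y=3}(x^2y/4+y^3/27)=1.0420\ldots$ and $27/25$, the Lagrangian of the tight $5$-cycle. For the latter, scale the weights to sum $1$ and let $t=x_5$ be the smallest. The value is
\[
t(x_1+x_3)(x_2+x_4)+x_2x_3(x_1+x_4-t)\le\frac{t(1-t)^2}4+\frac{(1-2t)^3}{27}\le\frac1{25}.
\]
As $\CS_3\CS_4\subseteq\CS_7$, all the numbers
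\[
1,\ \tfrac{65}{64},\ \tfrac{33}{32},\ \chi,\ \tfrac{65}{64}\chi,\ \tfrac{27}{25},\ \tfrac{27}{25}{\cdot}\tfrac{65}{64},\ \tfrac98,\ \tfrac87,\ \big(\tfrac{27}{25}\big)^2,\ \tfrac{27}{25}{\cdot}\tfrac{10}9,\ \tfrac{27}{25}{\cdot}\tfrac87,\ \big(\tfrac98\big)^2,\ \tfrac98{\cdot}\tfrac87
\]
lie in $\CS_7$. Consecutive terms satisfy \eqref{eq:next}. So $9/7$ is good and $a\ge1.139\cdot9/7>1.45$.
\end{proof}

Now let $r\ge9$ and let $a\ge1.45$ be maximal with $[1,a]\subseteq\CS_r$. Suppose that $a<r^r/r!$. Let $q\ge1$ be the largest element of $\CS_{r-1}$ with $q\le a-0.45$. For $p\in[1,a]$, the set $\CS_r$ contains
\[
f(p):=\max_{x+y=r}\Big(p\Big(\frac xr\Big)^r+q\Big(\frac x{r-1}\Big)^{r-1}y\Big).
\]
We have $f(1)\le q-1+\max_y\me^{-y}(1+\me y)=q-1+\me^{1/\me}\le a$. Hence $f(a)\le a$. Differentiating at $y=0$, we obtain $qL\le a$, where $L:=(r/(r-1))^{r-1}>2.5$.

If $q=\max\CS_{r-1}$, then $qL=r^r/r!>a$. Otherwise $q\ge a-1.45$, since by \cite{P15} no gap of $\CS_{r-1}$ is longer than $1$. Then $qL>2.5\max\{1,a-1.45\}\ge a$. Both cases are contradictory, so $[1,r^r/r!]\subseteq\CS_r$. Together with the gap of Erd\H os \cite{E}, this proves Theorem~\ref{th:all}.

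\section{Proof of Theorem~\ref{th:four}}\label{second}

Since $\CS_4\subseteq\CS_r$, we may assume that $r=4$. A model has parts $A,B,C,W$, disjoint sets $S',S''\subseteq B$ with union $S$, and a set $C^*\subseteq C$. Every pair in $B\times C$ has a cut of $A$. Every vertex of $A$ has a cut of $B$ and a cut of $C$. We require that \emph{no cut separates two vertices of $S$, or two vertices of $C^*$}. The edges are the following:
\begin{itemize}
\item a pair in $B\times C$ with two vertices separated by its cut;
\item a vertex of $W$ and a vertex of $A$ with two vertices separated by one of the cuts of the latter;
\item the transversals of $W,S',S'',C^*$.
\end{itemize}

Let $a,b,c,w$ be the masses of the parts. Let $\mu$ be the weighting normalised to mass $1$ on each part, and put $p:=\mu(S)$ and $q:=\mu(C^*)$. Let $L_A$ be the mean square of the $\mu$-bias of the cuts of $A$, with the index drawn from $\mu$. Define $L_B$ and $L_C$ likewise. Then $L_B\ge\beta^2$ and $L_C\ge\gamma^2$, where $\beta:=\max\{0,2p-1\}$ and $\gamma:=\max\{0,2q-1\}$. The value $Q$ satisfies
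\[
4Q=a^2bc(1-L_A)+wa(b^2+c^2)+wb^2c\,\varphi,
\]
where
\[
\varphi:=4\mu(S')\mu(S'')q-\frac acL_B-\frac{ac}{b^2}L_C .
\]
With $u:=b+c$ and $d:=u-2$, this can be written as
\begin{equation}\label{eq:master}
16(1-Q)=d^2(8-d^2)+(a-w)^2(b-c)^2+4a^2bcL_A-4bcw(\varphi b-w).
\end{equation}
If one of $a,b,c,w$ is zero, then $Q\le1$.

\begin{lemma}\label{lm:loc}
If $Q>1$, then $0<\varphi\le5/27$, $w<\varphi b$, $c\le a$, $b\le0.7a$, $b^2\le ac$ and $\sqrt{L_A}\le0.35\varphi$.
\end{lemma}

\begin{proof}
By \eqref{eq:master} we have $\varphi>0$, $w<\varphi b$, $a^2L_A<\varphi^2b^2/4$ and
\begin{equation}\label{eq:two}
d^2(8-d^2)+(a-w)^2(b-c)^2<\varphi^2b^3c\le(0.325\,\varphi u^2)^2 .
\end{equation}
We also use
\begin{align*}
a^2bc+b^2cw+c^2wa+w^2ab&=ac(ab+cw)+bw(bc+wa)\\
&\le(ac+bw)\max\{ab+cw,\,bc+wa\}\le4 .
\end{align*}
The last step holds because the two factors have sum $(a+w)(b+c)$ or $(a+b)(c+w)$, which is at most $4$.

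Let $J:=\max_p\big(a(1-\beta^2)+cp^2\big)$. Then $4Q\le4-w^2ab+wb^2(J-c)$, so $wa<b(J-c)$. If $c\ge2a$, then $J=c$, which is impossible. Hence $c<2a$, $J=4a^2/(4a-c)$ and $\varphi\le a/(4a-c)\le1/2$. Since $8-d^2\ge4$, \eqref{eq:two} gives $u<2.55$.

Suppose that $c>a$. Then $J-c\le a/3$, so $w<b/3$. From $c>a>4-u-b/3$ we get $d>b/3$. Now \eqref{eq:two} gives $4b^2/9<b^2u^2/16$, contradicting $u<2.55$. Thus $c\le a$ and $\varphi\le1/3$.

Write $b=u(1+t)/2$, and suppose that $\varphi\le\varphi_0$. Then $a>4-u-\varphi_0b$ and $a-w>4-u-2\varphi_0b$. So \eqref{eq:two} yields
\[
\frac d{(2+d)^2}<0.118\,\varphi_0,\qquad\text{and}\qquad\Big(\frac{4-u}{\varphi_0u}-1-t\Big)t<0.325\quad\text{if }t\ge0 .
\]
For $\varphi_0=1/3$ this gives $u<2.2$ and $t<0.28$. Hence $b<0.64u$, $c>0.36u$ and $a>0.6u$, so $b^2\le2ac$. Consequently
\[
\varphi\le p^2q-\beta^2-\gamma^2/2\le\tfrac58p^2-\beta^2\le\tfrac5{32}(1+\beta)^2-\beta^2\le\tfrac5{27}.
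\]
For $\varphi_0=5/27$ we get $u<2.1$ and $t<0.09$. Hence $b<0.545u$, $c>0.455u$ and $a>0.8u$. The remaining claims follow.
\end{proof}

We now prescribe some cuts, depending on a large integer $N$. Divide each of $A,B,C$ into four classes $A_i,B_i,C_i$, with $S\subseteq B_4$ and $C^*\subseteq C_1$.
\begin{itemize}
\item[(i)] The cells $S'\times C^*$, $S''\times C^*$ and $S\times(C\setminus C^*)$ get the three Hadamard cuts of $A$.
\item[(ii)] The classes $A_1,A_2,A_3$ get the Hadamard cuts of $B$ and of $C$, where $A_1$ separates $B_2$ from $B_3$. The class $A_4$ gets the same cut of $C$ as $A_1$, but with $C^*$ moved to the other side.
\item[(iii)] Put $R_2:=A_4$, $S_2:=B_4$ and $U_2:=B_3$. For $n=2,\dots,N-1$, split $R_n$ into four parts using the cells $U_n\times C_i$. One part is $R_{n+1}$, and another is called \emph{spare}. The other two are used to split $S_n$ into $S_{n+1}$ and $U_{n+1}$. Finally, $S=S_N$.
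\item[(iv)] Use the first $24$ spare classes to split $B_1$ into $24$ parts.
\end{itemize}

Some model has value above $1$. Indeed, make all splits equal, let $\mu(S')=\mu(S'')$, and balance every cut except the cut of $C$ given to $A_4$. With $b=c=1$ and $a=2-w$ we get $Q=1+w(\varphi-w)/4$ and $\varphi=p^2q-aq^2$. Now take $q$ small, and then $w$ small.

\begin{lemma}\label{lm:pin}
Suppose that $Q>1$. Then $p\le1.4\cdot2^{-N}$, and $\varphi,L_A,L_B\le p^4$. Moreover, $\mu(A_i)\ge0.23$, $|\mu(B_i)-1/4|\le0.1$ and $\mu(C_i)\ge0.11$ for all $i$, and each part of $R_n$ has measure at least $2\cdot4^{-n-1}$.
\end{lemma}

\begin{proof}
Suppose that a split into $k$ parts uses cells of measure at least $\omega$, and let $L$ be the relevant one of $L_A,L_B,L_C$. By \eqref{eq:split}, each part differs from the average by at most
\begin{equation}\label{eq:dev}
\tfrac12\sqrt{(1-1/k)L/\omega}.
\end{equation}
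The same holds, with $k=4$, for Hadamard cuts.

By Lemma~\ref{lm:loc}, $\varphi\le4\mu(S')\mu(S'')q-\beta^2-\gamma^2$. We have
\begin{gather*}
4\mu(S')\mu(S'')-\beta^2\le2\min\{\mu(S'),\mu(S'')\},\\
p^2-\beta^2\le2p/3,\qquad 2q/3-\gamma^2\le2(1-q).
\end{gather*}
So each cell in (i) has measure at least $\varphi/2$. By \eqref{eq:dev},
\[
\alpha:=\min_i\mu(A_i)\ge1/4-0.2144\sqrt\varphi\ge0.157 .
\]
The cuts of $C$ given to $A_1$ and $A_4$ have biases differing by $2q$, so $L_C\ge2\alpha q^2$. Insert this into the definition of $\varphi>0$ and maximise over $q$. With Lemma~\ref{lm:loc} we obtain
\[
\varphi\le\frac{p^4}{8\alpha},\qquad L_B\le\frac{0.49\,p^4}{8\alpha},\qquad L_C\le p^2q\le\frac{p^4}{2\alpha}.
\]
Therefore $|\mu(B_i)-1/4|\le0.1072\,p^2/\alpha$. Thus $p\le1/4+0.683p^2$, which gives $p<0.32$. Then $\varphi<0.0084$, and so $\alpha\ge0.23$. It follows that
\[
L_B\le0.267p^4,\qquad\sqrt{L_A}\le0.191p^4,\qquad\mu(C_i)\ge0.11,
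\]
and $|\mu(B_i)-1/4|\le0.47p^2$.

We show by induction on $n\ge2$ that $p\le1.4\cdot2^{-n}$, and that $\mu(S_n)$ and $\mu(U_n)$ are within $0.2\cdot2^np^2$ of $2^{-n}$. We have just seen this for $n=2$. If it holds for $n$, then $\mu(U_n)\ge0.6\cdot2^{-n}$. So \eqref{eq:dev} for the split of $R_n$ is at most $1.25\cdot2^{-3.5n}$. Combining this with the earlier steps, every part $T$ of $R_n$ satisfies
\[
4^{n+1}\mu(T)\ge16\cdot0.23-5\sum_{k\ge2}2^{-1.5k}>2 .
\]
Hence \eqref{eq:dev} for the split of $S_n$ is at most $0.13\cdot2^{n+1}p^2$. The error inherited from $S_n$ is at most $0.05\cdot2^{n+1}p^2$, so the claim on the measures follows. Finally, $y:=2^{n+1}p$ satisfies $y\le2.8$ and $y\le1+0.2y^2$, whence $y\le1.4$.
\end{proof}

Let the special edges be those in $W\times A_1\times B_2\times B_3$. From now on only those given by a set $E\subseteq A_1\times B_2\times B_3$ are kept. Deleting edges lowers the value, so both lemmas still apply to every weighting of value above~$1$.

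Let $K_0:=A_1\times B_2\times B_3$, and let $\Lambda>1$ be the supremum for $E=K_0$. When $Q>1$, the special edges weigh at least $0.23\cdot0.15^2\,wab^2$, while \eqref{eq:master} gives $Q-1\le wab^2\varphi/4$. So, for large $N$, the supremum for $E=\emptyset$ is at most $1$.

We claim that $[1,\Lambda]\subseteq\CS_4$ if $N$ is large enough. Suppose that $\CS_4$ misses some $(\sigma,\tau)\subseteq[1,\Lambda]$. Then $K_0$ is critical.

Arrange the $24$ parts of $B_1$ into $8$ triples, and the next $48$ spare classes into $16$ triples. By Lemma~\ref{lm:pin} and \eqref{eq:dev}, there is a constant $\kappa\in(0,1)$, independent of the large integer $N$, such that all these classes have measure at least $2\kappa$ whenever the value exceeds~$1$.

In each round we split the three factors of the critical box into four parts each. We also split the first class of each triple into three parts, which form its new triple. The other two classes of the old triples supply the cells:
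\begin{itemize}
\item The splits in $B$ need $2\cdot4+8\cdot3=32$ cells. We use the $32$ such classes in $A$.
\item The splits in $A$ need $4+16\cdot3=52$ cells. We take them from the $64$ products of such a class in $B$ with some $C_i$.
\end{itemize}
The new cuts can be balanced without separating $S$, since every class $T\subseteq B$ being split has $\mu(T\cup S)\le1/2$.

Perform $n$ rounds and take a weighted model as in Lemma~\ref{lm:loss}. Let $G_k$ be the product of the measures of the three factors of $K_k$, so that $w_k=wab^2G_k$. By Lemma~\ref{lm:loc}, $a^2bc\ge wab^2$. So Lemma~\ref{lm:loss} shows that the cuts of round $k+1$ contribute at most $4G_k$ to each of $L_A$ and $L_B$. By Lemma~\ref{lm:pin}, they also contribute at most $\varepsilon_N:=4\cdot16^{-N}$.

We show by induction that, after round $k$, the factors of $K_k$ have measure at most $2\cdot4^{-k}$ and the classes of the triples have measure at least $\kappa3^{-k}$. If this holds for $k$, then every deviation \eqref{eq:dev} in round $k+1$ is at most
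\[
\theta_k:=\Big(\frac{3^k\min\{\varepsilon_N,\,32\cdot64^{-k}\}}{0.11\,\kappa}\Big)^{1/2}.
\]
Here $4^k\theta_k=O((\sqrt3/2)^k)$ uniformly in $N$, and each $\theta_k$ tends to $0$ as $N\to\infty$. So we may fix $N$, independently of the gap, with $\sum_k4^{k+1}\theta_k\le\kappa$. Adding up the deviations, the factors of $K_{k+1}$ have measure at most $(1+\kappa)4^{-k-1}$, and the new triples have classes of measure at least $(2\kappa-\kappa)3^{-k-1}$. This completes the induction.

Thus $\eta\le w_n\le 8wab^2\cdot64^{-n}\le32\cdot64^{-n}$, which is false for large $n$. Hence $[1,\Lambda]\subseteq\CS_4$, and Theorem~\ref{th:four} holds with $\delta:=\Lambda-1$.

\begin{thebibliography}{99}

\bibitem{BT} R.~Baber and J.~Talbot, \emph{Hypergraphs do jump}, Combin.\ Probab.\ Comput.\ \textbf{20} (2011), 161--171.

\bibitem{BS} W.~G. Brown and M.~Simonovits, \emph{Digraph extremal problems, hypergraph extremal problems, and the densities of graph structures}, Discrete Math.\ \textbf{48} (1984), 147--162.

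\bibitem{E} P.~Erd\H os, \emph{On extremal problems of graphs and generalized graphs}, Israel J.\ Math.\ \textbf{2} (1964), 183--190.

\bibitem{FR} P.~Frankl and V.~R\"odl, \emph{Hypergraphs do not jump}, Combinatorica \textbf{4} (1984), 149--159.

\bibitem{GS} B.~Gillott and B.~R. Shaw, \emph{A note on hypergraph non-jumps}, arXiv:2612.05804, 2026.

\bibitem{Gr} C.~Grosu, \emph{On the algebraic and topological structure of the set of Tur\'an densities}, arXiv:1403.4653, 2014.

\bibitem{Gu} Q.~Gu, \emph{Counterexamples to Erd\H os Problem 1075}, 2026, as cited in \cite{GS}.

\bibitem{LL} H.~Li and X.~Liu, \emph{On the structure of uniform Tur\'an densities}, arXiv:2610.07049, 2026.

\bibitem{LM} X.~Liu and D.~Mubayi, \emph{The number $4/9$ is a non-jump for $3$-graphs}, arXiv:2605.13567, 2026.

\bibitem{LP} X.~Liu and O.~Pikhurko, \emph{Intervals of hypergraph Tur\'an densities}, arXiv:2605.25914, 2026.

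\bibitem{Pe} Y.~Peng, \emph{On jumping densities of hypergraphs}, Graphs Combin.\ \textbf{25} (2009), 759--766.

\bibitem{P14} O.~Pikhurko, \emph{On possible Tur\'an densities}, Israel J.\ Math.\ \textbf{201} (2014), 415--454.

\bibitem{P15} O.~Pikhurko, \emph{The maximal length of a gap between $r$-graph Tur\'an densities}, Electron.\ J.\ Combin.\ \textbf{22}(4) (2015), P4.15.

\end{thebibliography}
\end{document}
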